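\documentclass[reqno,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ran}{Ran}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title[Limit-Periodic Leading Coefficients]{Absolutely Continuous Spectrum and Absence of Gaps for Elliptic Operators with Limit-Periodic Leading Coefficients in Dimension Two.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the operator $a^{-1}(-\nabla\cdot g\nabla+V)$ in the plane. Its coefficients are limit-periodic, with analytic periodic components that decrease super exponentially. We prove that the spectrum is purely absolutely continuous. It contains a semiaxis if the leading coefficients are close to periodic ones whose geodesic flow has a Diophantine invariant graph torus. For a weakly modulated medium with $V=0$, the spectrum is $[0,\infty)$.
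\end{abstract}

\maketitle

\section{Main Results.}

The subject of this paper is the self-adjoint operator
\begin{equation}\label{H}
H=a^{-1}\bigl(-\nabla\cdot g\nabla+V\bigr)\quad\text{in }L_2(\R^2,a\,dx).
\end{equation}
Here $g(x)$ is a real symmetric matrix, $a(x)$ and $V(x)$ are real functions, and $g$, $a$ are bounded below by positive constants. All three coefficients are limit-periodic:
\begin{equation}\label{sums}
g=\sum_{r=0}^\infty g_r,\qquad a=\sum_{r=0}^\infty a_r,\qquad V=\sum_{r=0}^\infty V_r .
\end{equation}
The $r$-th terms are real and periodic with respect to $2^r\Gamma$, where $\Gamma$ is an arbitrary lattice. They extend analytically to a strip $|\operatorname{Im}x|<\sigma$. Writing $\|\cdot\|_\sigma$ for the supremum over the strip, we assume
\begin{equation}\label{decay}
\|g_r\|_\sigma+\|a_r\|_\sigma+\|V_r\|_\sigma\le \hat C\exp(-2^{\eta r}).
\end{equation}
For $V=0$, the operator describes acoustic waves. It also describes the two polarizations of light in a planar dielectric: $g=I$ and $a$ is the permittivity, or $a=1$ and $g$ is its inverse.

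In dimension one, a limit-periodic potential typically produces a Cantor spectrum, which is absolutely continuous when the components decrease fast enough; see \cite{AS} and the survey \cite{DF}. In higher dimensions, gaps are expected to be rare. The Bethe--Sommerfeld conjecture states that the spectrum of a periodic operator contains a semiaxis. For Schr\"odinger operators it is proved in \cite{PoS,DT} in the plane and in \cite{Pa} in all dimensions. General perturbations of lower order are treated in \cite{PS}. Much less is known when the leading coefficients vary; see \cite{Ku}. Vorobets \cite{Vo} proves the conjecture for planar photonic crystals with a separable permittivity. Ammari, Gao and Qiu \cite{AGQ} show that it fails for planar operators in divergence form if discontinuous coefficients are allowed. Absolute continuity of periodic spectra goes back to Thomas \cite{Th}. For variable metrics in the plane it is proved in \cite{Mo,BS,KuL,SS}.

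The closest results for non-periodic operators are due to Karpeshina and Lee. They prove that the absolutely continuous spectrum of $(-\Delta)^l+V$ in the plane contains a semiaxis when $V$ is limit-periodic with decay of the type \eqref{decay}. The case $l\ge6$ is in \cite{KL1,KL2}, and the case $l=1$, with trigonometric polynomials $V_r$, is in \cite{KL3}. Potentials that are periodic in one direction are considered in \cite{SkS}, and quasi-periodic potentials in \cite{KPS}. These papers do not exclude singular spectrum. Kr\"uger \cite{Kr} excludes it for a class of limit-periodic potentials on $\Z^d$. In all these works the principal part has constant coefficients. We know of no earlier result on either question, at high energies in the plane, for genuinely two-dimensional limit-periodic leading coefficients.

To state our results we need a condition on a periodic background. For a matrix function $G$ and a diffeomorphism $\Phi$, put $\Phi_*G=(\Phi'\,G\,\Phi'^{\,T})\circ\Phi^{-1}$.

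\begin{Def}\label{D:ruled}
Let $\tau\ge1$. A positive, analytic, $\Gamma$-periodic matrix function $G$ is \emph{$\tau$-ruled} if there is an analytic diffeomorphism $\Phi(x)=Mx+\psi(x)$, with $M$ linear and $\psi$ $\Gamma$-periodic, such that $\Phi_*G=\diag(1,h)$ for some function $h$, and
\begin{equation}\label{dio}
|q_1|\ge\gamma|q|^{-\tau}
\end{equation}
for some $\gamma>0$ and all $q\ne0$ in the lattice dual to $M\Gamma$.
\end{Def}

In the new coordinates, the horizontal lines are geodesics of the metric $G^{-1}$. They form a Diophantine invariant torus of the geodesic flow. A constant matrix is $1$-ruled, since we may choose $M^{-1}e_1$ in a badly approximable direction. So is $G=(f_1(x_1)+f_2(x_2))^{-1}I$, for any positive analytic periodic $f_1,f_2$. In this case take $\Phi=(\phi,\partial_s\phi)$, where
$$\phi=\int\sqrt{f_1+s}\,dx_1+\int\sqrt{f_2-s}\,dx_2 .$$
The slope of $M^{-1}e_1$ is strictly monotone in $s$, so \eqref{dio} holds with $\tau=1$ for suitable small $s$.

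We prove the following results.
\begin{enumerate}
\item Let $K^2$ be the supremum over $x$ of the ratio of the larger eigenvalue of $g(x)$ to the smaller one. If $\eta\ge4K+6$, the spectrum of $H$ is purely absolutely continuous (Theorem \ref{T:ac}). No smallness is assumed. For isotropic media the condition is $\eta\ge10$.

\item Let $g_*$, $a_*$ be positive, $\Gamma$-periodic, and bounded and analytic in the strip. Suppose that $g_*/a_*$ is $\tau$-ruled and $\eta\ge24\tau+108$. There is $\varepsilon>0$ such that, if
\begin{equation}\label{small}
\|g_0-g_*\|_\sigma+\|a_0-a_*\|_\sigma\le\varepsilon,\qquad
\|g_r\|_\sigma+\|a_r\|_\sigma\le\varepsilon\exp(-2^{\eta r}),\quad r\ge1,
\end{equation}
then the spectrum of $H$ contains a semiaxis (Theorem \ref{T:BS}). Neither $V$ nor the contrast of the background has to be small.

\item Let $g_*=I$, $a_*=1$, $V=0$ and $\eta\ge132$. If \eqref{small} holds with a sufficiently small $\varepsilon$, the spectrum of $H$ is $[0,\infty)$ (Theorem \ref{T:nogap}). By the first result it is purely absolutely continuous. Thus such a medium has no band gap and no bound state at any frequency.
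\end{enumerate}

For the last two results we use the recurrent procedure of Karpeshina and Lee \cite{KL1,KL2,KL3}. One approximates $H$ by periodic operators and follows a piece of the isoenergetic curve. Resonant points are removed from it by studying the zeros of a determinant as a function of a complex parameter on the curve. We estimate the determinant by Cartan's lemma, as in \cite{Bo}.

The difficulty lies in starting the procedure. At energy $\lambda$ the variable part of $H$ has size $\lambda$, so Bloch waves are not close to plane waves. Moreover, the geodesic flow may have chaotic regions, and there are no formulas for the corresponding eigenvalues. We show that such formulas are not needed. In the coordinates of Definition \ref{D:ruled}, a strip around the axis $\xi_2=0$ is a barrier in momentum space. Eigenvalues living above it increase along our curve, and those living below it decrease. So none of them stays in resonance for long.

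The first result is proved separately. We show that the spectral measures of the periodic approximations converge in total variation, a strategy used in dimension one in \cite{AS}. On a line in the space of quasimomenta, and for most energies, all Bloch eigenvalues that are near the given energy at a given point have nearly the same nonzero slope. This allows us to move the contour of integration away from the poles of the resolvent. On the new contour, the next periodic component is a small perturbation.

The lower bounds on $\eta$ are not optimized, but super exponential decay is used in an essential way. So is dimension two. We make no claim about quasi-periodic coefficients.

Section \ref{S:rec} contains the recurrent procedure. The second and third results are deduced from it in Section \ref{S:BS}. Section \ref{S:ac} proves absolute continuity and uses only Lemma \ref{L:cartan} from the earlier sections.

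\section{Recurrent Procedure.}\label{S:rec}

\subsection{Periodic Operators and Determinants.}

Below, $p=2^j$ is a large power of two, and $H_p$ is the operator \eqref{H} with the sums \eqref{sums} cut at $r=j$. Let $D=-i\nabla$, and let $\Gamma_p^*$ be the lattice dual to $p\Gamma$. The spectrum of $H_p$ is the union over $k\in\R^2$ of the spectra of the Bloch operators
$$H_p(k)=a^{-1}\bigl((D+k)\cdot g(D+k)+V\bigr)$$
on the torus $\R^2/p\Gamma$, taken with the truncated coefficients. If $P$ is a multiple of $p$ and we regard $H_p$ as $P\Gamma$-periodic, its Bloch operator becomes
\begin{equation}\label{fold}
\bigoplus_{b\in\Gamma_P^*/\Gamma_p^*}H_p(k+b).
\end{equation}
We write $\lambda=\rho^2$ and $d_p(k)=\dist(\lambda,\spec H_p(k))$. In Sections \ref{S:rec} and \ref{S:BS}, the positive constants $c,C$ do not depend on $p$, $k$ or $\lambda$, unless we say otherwise.

Only the ellipticity bounds and the supremum norms of the coefficients are used in Subsections 2.1, 2.2 and 2.4. There, $H_p$ may be any $p\Gamma$-periodic operator obeying such bounds.

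Fix $\rho\ge1$ and $k^0\in\R^2$. For a function $U$ with $|U|\le C\rho^2$ and for complex $k$, put
$$T(k)=(D+k)\cdot g(D+k)+U,\qquad \cT(k)=\Theta^{-1}T(k)\Theta^{-1},$$
where $\Theta=(|D+k^0|^2+\rho^2)^{1/2}$. The operators $\cT(k)$ are bounded and analytic in $k$. Suppose that $U=V-\lambda a$, that $k$ is real, and that $|k-k^0|\le10\rho$. Then the forms of $\Theta^2$ and $H_p(k)+C\rho^2$ are comparable, and so
\begin{equation}\label{dT}
c\bigl(1+\rho^2/d_p(k)\bigr)\le\|\cT(k)^{-1}\|\le C\bigl(1+\rho^2/d_p(k)\bigr).
\end{equation}

We use Cartan's estimate in the following form \cite[Lecture 11]{Le}. Let $f$ be analytic for $|z|\le3$, with $|f|\le e^{L_0}$ there. Suppose $|f(z_1)|\ge e^{-L_0}$ for some $|z_1|\le1$, where $L_0\ge1$. Then $f$ has at most $CL_0$ zeros in $|z|\le2$, and for every real $S$,
$$\meas\{t\in[-1,1]:|f(t)|\le e^{-S}\}\le Ce^{-cS/L_0}.$$

\begin{Lem}\label{L:cartan}
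Let $k(z)$ be analytic for $|z-t_0|\le3\ell$, with $t_0$ real and $|k(z)-k^0|\le10\rho$. Suppose that $\|\cT(k(z_1))^{-1}\|\le e^L$ for some $L\ge1$ and some $z_1$ with $|z_1-t_0|\le\ell$. Put $I=[t_0-\ell,t_0+\ell]$. Then $\cT(k(t))$ is invertible for all but at most $C\rho^2p^2L$ points $t\in I$, and
$$\meas\bigl\{t\in I:\|\cT(k(t))^{-1}\|\ge e^S\bigr\}\le C\ell\exp\Bigl(-\frac{cS}{\rho^2p^2L}\Bigr).$$
\end{Lem}

\begin{proof}
If $C_1$ is large, then $\operatorname{Re}\cT(k)\ge c$ on the span of the Fourier modes $q$ with $|q+k^0|>C_1\rho$. Let $F(k)$ be the Schur complement on the remaining modes. It is an analytic matrix of size $n\le C\rho^2p^2$, and
$$\|F\|\le C,\qquad \|F^{-1}\|\le\|\cT^{-1}\|\le C\|F^{-1}\|.$$
Looking at singular values, we obtain $\|\cT^{-1}\|^{-n}\le|\det F|\le C^n\|\cT^{-1}\|^{-1}$. It remains to apply Cartan's estimate to $\det F(k(z))$, with $L_0=C\rho^2p^2L$.
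\end{proof}

\begin{Lem}\label{L:pert}
Let $\lambda=\rho^2$ be a simple eigenvalue of $H_p(k^0)$, and let all other eigenvalues be at distance at least $\delta$ from it, $\delta\le1$. Then it continues to an analytic function $E(k)$ in the complex ball $|k-k^0|\le c\delta/\rho$, and $|E-\lambda|\le\delta/4$ there. For real $k$, all other eigenvalues are at distance at least $\delta/2$ from $\lambda$.

Suppose the coefficients are changed by at most $\nu\le c\delta/\rho^2$ in the supremum norm, the periods being kept. Then the new operator has an eigenvalue with the same properties, and it differs from $E(k)$ by at most $C\rho^2\nu$.
\end{Lem}

\begin{proof}
Let $\cT(k,\zeta)$ correspond to $U=V-\zeta a$. For $\delta/4\le|\zeta-\lambda|\le\delta/2$ we have $\|\cT(k^0,\zeta)^{-1}\|\le C\rho^2/\delta$. Changing $k$ and the coefficients changes $\cT$ by at most $C|k-k^0|/\rho+C\nu$. Hence the bound on the inverse persists, and there is still exactly one simple eigenvalue inside the annulus. The maximum principle gives $\|(\zeta-E(k))\cT(k,\zeta)^{-1}\|\le C\rho^2$ for $|\zeta-\lambda|\le\delta/2$. The Neumann series now yields the last assertion.
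\end{proof}

\subsection{Nonresonant Arcs.}

Put
$$m=2\tau+7,\qquad \alpha=2m+4,$$
so that $6\alpha=24\tau+108\le\eta$. Fix $\lambda=\rho^2\ge1$ and linear coordinates $(k_1,k_2)$ in the plane of quasimomenta. They may differ from the standard ones by a bounded map with a bounded inverse; this affects only the constants.

\begin{Def}\label{D:adm}
The operator $H_p$ is \emph{admissible} if $\rho\le p^m$ and there are a point $k^0=(k_1^0,t_0)\in\R^2$ and a number $\delta\in[\exp(-p^\alpha),p^{-10m}]$ with the following properties.
\begin{enumerate}
\item[(A1)] $\lambda$ is a simple eigenvalue of $H_p(k^0)$, and all other eigenvalues are at distance at least $\delta$ from it.
\item[(A2)] The function $E$ of Lemma \ref{L:pert}, and the solution $\varkappa$ of $E(\varkappa(t),t)=\lambda$ with $\varkappa(t_0)=k_1^0$, satisfy
$$\partial_1E(k^0)\ge1+\frac1p,\qquad|\varkappa'(t_0)|\le\frac12-\frac1p,\qquad|\varkappa''(t_0)|\ge p^{-m-1}.$$
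\item[(A3)] Put $k(t)=(\varkappa(t),t)$. For every $b\in\R^2$ with $\dist(b,\Gamma_p^*)\ge\delta^4$, there is a real $t$ such that $|t-t_0|\le\delta^3$ and $d_p(k(t)+b)\ge\exp(-p^{2\alpha})$.
\end{enumerate}
\end{Def}

Condition (A3) says that no translate of the arc, other than a trivial one, lies along the isoenergetic set. The arc is defined on the required interval. Indeed, by Cauchy's estimates, $\nabla E$ varies by at most $C\rho^2\delta^{1/4}=o(1/p)$ in the complex ball of radius $10\delta^{5/4}$ around $k^0$. Hence $\varkappa$ is analytic for $|t-t_0|\le\delta^{5/4}$, and $|\varkappa'|\le1/2$ there. It follows that $\varkappa''$ varies by at most $C\delta^{1/2}$ for $|t-t_0|\le3\delta^3$. In particular, the inequalities in (A2) hold at all real points $k(t)$ with $|t-t_0|\le3\delta^3$, if $p$ is replaced in them by $2p$.

We shall twice need an elementary estimate. Suppose that $|\varkappa'|\le1/2$ and $|\varkappa''|\ge c_0$ on an interval, and let $t$ range over those points for which $t$ and $t+b_2$ lie in it. For $0<\mu<|b|/4$,
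\begin{equation}\label{shift}
\meas\{t:|\varkappa(t)+b_1-\varkappa(t+b_2)|\le\mu\}\le\frac{4\mu}{c_0|b|}.
\end{equation}
If $|b_2|\le|b_1|$, the function under the modulus is at least $|b|/3$ in absolute value. Otherwise its derivative is at least $c_0|b|/2$ in absolute value.

\subsection{The First Approximation.}

In this subsection we assume the hypotheses of the second result of Section 1.

\subsubsection{Straightening the Metric.}
Let $G^{(p)}$ be the quotient $g/a$ of the truncated coefficients. The following lemma is proved by Kolmogorov's iteration \cite{Ko}, with one periodic component added at each step.

\begin{Lem}\label{L:kam}
If $\varepsilon$ is sufficiently small, then for every $p$ there is a diffeomorphism $\Phi(x)=Mx+\psi(x)$, with $\psi$ $p\Gamma$-periodic, such that $\Phi_*G^{(p)}=\diag(1,h)$. The lattice dual to $M\Gamma$ satisfies \eqref{dio}. The constant $\gamma$, the norms of $M^{\pm1}$, and the bounds for the derivatives of $\Phi^{\pm1}$ in some complex strip are all uniform in $p$.
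\end{Lem}

\begin{proof}
We first apply the diffeomorphism that straightens $g_*/a_*$. We may then assume that $\Gamma$ itself satisfies \eqref{dio}, and that
$$G^{(p)}=\diag(1,h_*)+\sum_{2^r\le p}G_r .$$
Here $G_r$ is $2^r\Gamma$-periodic and is bounded by $C\varepsilon\exp(-2^{\eta r})$ in a smaller strip. Put $G_r=0$ for $2^r>p$.

At step $j\ge0$ we have a lattice $\Gamma_j$ satisfying \eqref{dio} and a $2^j\Gamma_j$-periodic matrix $G$. This matrix is the image of $\diag(1,h_*)+G_0+\dots+G_j$ under the previous changes of variables. Let $e_j$ be the supremum of $|G^{11}-1|+|G^{12}|$ in the current strip, so that $e_0\le C\varepsilon$. We look for a map $x\mapsto x+Ax+\psi(x)$, where $A$ is a constant matrix with $A_{21}=A_{22}=0$. The linearized equations are
$$2(A_{11}+\partial_1\psi_1)=1-G^{11},\qquad
\partial_1\psi_2+A_{12}G^{22}=-G^{12}-G^{22}\partial_2\psi_1 .$$
The constants $A_{11}$, $A_{12}$ are determined by taking mean values; note that $G^{22}\ge c$. The functions $\psi_1,\psi_2$ are then found by Fourier series, and they have all the periods of $G$.

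The divisors satisfy $|q_1|\ge\gamma2^{-j(1+\tau)}|q|^{-\tau}$. Hence, after narrowing the strip by $c2^{-j}$, we have $|A|+|\psi|+|\psi'|\le C^{j+1}e_j$. In the transformed matrix, the error is quadratic in these quantities and $e_j$. Adding the image of $G_{j+1}$ and enlarging $C$, we get
$$e_{j+1}\le C^{j+1}e_j^2+C\varepsilon\exp(-2^{\eta(j+1)}).$$
The new lattice is $\Gamma_{j+1}=(I+A)\Gamma_j$. Since $(I+A)e_1=(1+A_{11})e_1$, the first components of the dual vectors are simply divided by $1+A_{11}$. Thus \eqref{dio} persists, and $\gamma$ changes by a factor $1+O(|A|)$.

For small $\varepsilon$, induction gives $e_j\le\varepsilon^{1/2}(2C)^{-2j}$, and so $\sum_jC^{j+1}e_j=O(\varepsilon^{1/2})$. This justifies the uniformity of the constants used above. It also shows that the compositions converge in a fixed strip.
\end{proof}

Now let $\lambda=\rho^2$ be large, and choose $p$ so that
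\begin{equation}\label{p1}
\rho\le p^m<2^m\rho .
\end{equation}
The map $u\mapsto\bigl((a/|\det\Phi'|)^{1/2}u\bigr)\circ\Phi^{-1}$ is unitary onto $L_2(\R^2)$. It turns $H_p$ into
$$D_1^2+D_2hD_2+W,$$
where $h\ge c$, and the real functions $h$, $W$ are uniformly bounded in a complex strip. Bloch functions go to Bloch functions, and $k$ is replaced by $(M^T)^{-1}k$. We take the components of this vector as the coordinates $(k_1,k_2)$, and keep them for all later steps at this $\lambda$.

The operator $H_p(k)$ is now a matrix indexed by the \emph{sites} $\xi\in k+\Gamma_p^*$, with entries
\begin{equation}\label{matrix}
\xi_1^2\delta_{\xi\xi'}+\xi_2\xi_2'\,\hat h(\xi-\xi')+\hat W(\xi-\xi').
\end{equation}
By the Cauchy--Schwarz inequality and Parseval's identity, there is $\sigma_1>0$ such that
\begin{equation}\label{fourier}
\sum_{q\in\Gamma_p^*}\bigl(|\hat h(q)|+|\hat W(q)|\bigr)e^{2\sigma_1|q|}\le Cp .
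\end{equation}
By \eqref{dio} and \eqref{p1},
\begin{equation}\label{sep}
\rho|q_1|\ge cp^{m-1-2\tau}=cp^6\qquad\text{for }q\in\Gamma_p^*,\quad0<|q|\le200p .
\end{equation}

\subsubsection{The Barrier.}
Fix a real reference point $k$. Call a site \emph{resonant} if $|\xi_2|\le50p$ and $|\xi_1^2-\lambda|\le p^5$. By \eqref{sep}, there is at most one resonant site with $\xi_1>0$ and at most one with $\xi_1<0$. We can therefore choose $R\in\{p,4p,16p\}$ so that no resonant site has $R\le|\xi_2|\le3R$. Divide the sites into the following blocks:
\begin{enumerate}
\item the half-planes $B_\pm=\{\pm\xi_2>2R\}$;
\item the disks of radius $p/2$ around the resonant sites with $|\xi_2|<R$;
\item the set $B_0$ of all remaining sites.
\end{enumerate}
Let $\mathcal A$ consist of the centers of the disks and of the sites with $|\xi_2|>3R$. Each point of $\mathcal A$ is at distance at least $p/2$ from the blocks that do not contain it.

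We let the quasimomentum vary in the box
$$\mathcal Q=\{k':|k_1'-k_1|\le C/\rho,\ |k_2'-k_2|\le2\},$$
and let the blocks and $\mathcal A$ move with it. For $k'\in\mathcal Q$, every site outside $\mathcal A$ satisfies
\begin{equation}\label{off}
|\xi_2|\le50p,\qquad|\xi_1^2-\lambda|\ge p^5-C .
\end{equation}
Let $H^\circ(k')$ be the block-diagonal part of $H_p(k')$.

\begin{Lem}\label{L:barrier}
Let $k'\in\mathcal Q$. The $n$-th eigenvalues of $H_p(k')$ and $H^\circ(k')$ differ by at most $e^{-cp}$, if one of them lies in $[\lambda-1,\lambda+1]$. The block $B_0$ has no eigenvalue in this interval.
\end{Lem}

\begin{proof}
The operators $H^\circ+\theta(H_p-H^\circ)$, $0\le\theta\le1$, are convex combinations of conjugates of $H_p$ by diagonal unitary matrices. So they have a common form domain and discrete spectrum. Let $u$ be a normalized eigenvector of one of them, with an eigenvalue within $2$ of $\lambda$. Put
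$$\omega(\xi)=\exp\bigl(\sigma_1\min\{p,\dist(\xi,\mathcal A)\}\bigr).$$
Write the eigenvalue equation at the sites outside $\mathcal A$. By \eqref{matrix}, \eqref{fourier} and \eqref{off},
$$\|\omega u\|\le1+Cp^{-5}p^3\|\omega u\|,$$
and hence $\|\omega u\|\le2$.

If $\xi$ and $\xi'$ lie in different blocks, then $\dist(\xi,\mathcal A)+|\xi-\xi'|\ge p/2$, and $|\xi_2|,|\xi_2'|\le Cp+|\xi-\xi'|$. Using \eqref{fourier} again, we get
$$|\langle(H_p-H^\circ)u,u\rangle|\le Cp^3e^{-\sigma_1p/2}.$$
This bounds the derivative of the eigenvalue in $\theta$ and proves the first assertion. On $B_0$, the last two terms of \eqref{matrix} define an operator of norm at most $Cp^2$. So the second assertion follows from \eqref{off}.
\end{proof}

Consider next the block given by a disk with center $\xi$. We allow $\xi$ to be complex, with $|\xi_1^2-\lambda|<10p^5$ and $|\xi_2|<100p$. By \eqref{sep}, the number $\xi_1^2$ is at distance at least $cp^6$ from the corresponding numbers at the other sites of the disk. The rest of the matrix has norm at most $Cp^2$. Thus only one eigenvalue of the block can be near $\lambda$. It is an analytic function of $\xi$ alone, and second order perturbation theory gives
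\begin{equation}\label{Z}
Z(\xi)=\xi_1^2+\hat h(0)\xi_2^2+\hat W(0)+O(p^{-2}).
\end{equation}
By Rouch\'e's theorem, the equation $Z=\lambda$ has two analytic solutions $\xi_1=\varkappa_\pm(\xi_2)$, close to $\pm\rho$. Apply Cauchy's estimates to the remainder in \eqref{Z}. For real $t$ with $|t|\le60p$, and for real $\xi$ with $|\xi_2|\le60p$, $|\xi_1^2-\lambda|\le2p^5$ and $\pm\xi_1>0$, we obtain
\begin{equation}\label{kappa}
|\varkappa_\pm'(t)|\le\frac{C(1+|t|)}\rho,\qquad\mp\varkappa_\pm''(t)\ge\frac c\rho,\qquad\pm\partial_1Z(\xi)\ge\rho .
\end{equation}
In particular, $|Z(\xi)-\lambda|\ge\rho|\xi_1-\varkappa_\pm(\xi_2)|$.

\subsubsection{The First Nonresonant Arc.}
Put $k_*(t)=(\varkappa_+(t),t)$ for $|t|\le1$. Given $b\in\R^2$, we construct the blocks with the reference point $k_*(0)+b$. By \eqref{kappa}, the curve $k_*(t)+b$ stays in the corresponding box $\mathcal Q$.

\begin{Lem}[Geometric Lemma]\label{L:geom}
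Let $0<\mu<1$. Outside a set of $t$ of measure at most $C(\rho^2p^2\mu+\sqrt\mu)$, an eigenvalue of $H^\circ(k_*(t)+b)$ within $\mu$ of $\lambda$ can come only from the disk with $\xi_1>0$. If $\beta=\dist(b,\Gamma_p^*)>\mu$, this disk gives such an eigenvalue only on a set of measure at most $C\mu/\beta$.
\end{Lem}

\begin{proof}
On $B_+$, the derivative of \eqref{matrix} with respect to $t$ is
$$2\varkappa_+'(t)\xi_1\delta_{\xi\xi'}+2\sqrt{\xi_2\xi_2'}\,\hat h(\xi-\xi')+\bigl(\sqrt{\xi_2}-\sqrt{\xi_2'}\bigr)^2\hat h(\xi-\xi').$$
Since $h\ge c$ and $\xi_2,\xi_2'\ge p$, the second matrix is bounded below by $cp$. By \eqref{fourier}, the third has norm at most $C$. A normalized eigenvector $u$ with an eigenvalue in $[\lambda-1,\lambda+1]$ satisfies $\|\xi_1u\|\le C\rho$. So the first matrix contributes $O(1)$ to the derivative of that eigenvalue.

Hence each ordered eigenvalue of $B_+$ increases with speed at least $1$ while it is in $[\lambda-1,\lambda+1]$. In the same way, the eigenvalues of $B_-$ decrease. By the min-max principle, at most $C\rho^2p^2$ eigenvalues enter this interval. So the half-planes exclude a set of measure at most $C\rho^2p^2\mu$.

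The center of a disk has the form $k_*(t)+b'$, with $b'\in b+\Gamma_p^*$. Its eigenvalue can be within $\mu$ of $\lambda$ only if
$$|\varkappa_+(t)+b_1'-\varkappa_\pm(t+b_2')|\le\mu/\rho,$$
where the sign is that of $\xi_1$. For the lower sign, the function under the modulus has second derivative at most $-c/\rho$. This excludes a set of measure at most $C\sqrt\mu$. For the upper sign we use \eqref{shift} with $c_0=c/\rho$ and $|b'|\ge\beta$.
\end{proof}

\begin{Lem}\label{L:first}
If $\lambda$ is sufficiently large and $p$ is given by \eqref{p1}, then $H_p$ is admissible.
\end{Lem}

\begin{proof}
Put $\delta=p^{-10m}$. For $b=0$, the center of the disk with $\xi_1>0$ is $k_*(t)$, and its eigenvalue equals $\lambda$. By Lemma \ref{L:geom}, there is $t_0\in[-1/2,1/2]$ such that all other eigenvalues of $H^\circ(k_*(t_0))$ are at distance at least $3\delta$ from $\lambda$.

By Lemmas \ref{L:barrier} and \ref{L:pert}, $H_p(k)$ has a simple eigenvalue $E(k)$, analytic in the ball $|k-k_*(t_0)|\le c\delta/\rho$, and $|E-Z|\le e^{-cp}$ at the real points of this ball. The third derivatives of $E$ and $Z$ in a smaller ball are bounded by a power of $p$. By interpolation, the derivatives of $E-Z$ of order at most two are $O(e^{-cp})$ at its real points, with a smaller $c$. Therefore the solution $\varkappa$ of $E(\varkappa(t),t)=\lambda$ is $O(e^{-cp})$-close to $\varkappa_+$ in $C^2$ for $|t-t_0|\le\delta^3$. Now (A1) holds at $k^0=(\varkappa(t_0),t_0)$, and (A2) follows from \eqref{kappa}.

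Let $\dist(b,\Gamma_p^*)\ge\delta^4$. Lemma \ref{L:geom} with $\mu=\delta^{10}$ excludes a set of measure at most $C\delta^5$. So some $t$ with $|t-t_0|\le\delta^3$ remains. For this $t$, Lemma \ref{L:barrier} gives
$$d_p(k(t)+b)\ge\delta^{10}-O(e^{-cp})\ge\exp(-p^{2\alpha}).$$
This is (A3).
\end{proof}

\subsection{Next Steps of Approximation.}

\begin{Lem}\label{L:step}
There is $p_*$, independent of $\lambda$, with the following property. Let $p\ge p_*$ and $P=p^3$, and let $H_p$ be admissible. Let $H_P$ be a $P\Gamma$-periodic operator whose coefficients differ from those of $H_p$ by at most $\nu=\exp(-2p^{6\alpha})$. Then $H_P$ is admissible.
\end{Lem}

\begin{proof}
Let $k(t)$, $t_0$ and $\delta$ be as in Definition \ref{D:adm}, and put $I=[t_0-\delta^3,t_0+\delta^3]$. Suppose that $\dist(b,\Gamma_p^*)\ge\delta^4$. By (A3) and \eqref{dT}, Lemma \ref{L:cartan} applies to the curve $k(z)+b$ with $L=2p^{2\alpha}$. Since $\rho^2p^2\le p^{\alpha-2}$, we get, for $S>0$,
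\begin{equation}\label{ldt}
\meas\{t\in I:d_p(k(t)+b)\le e^{-S}\}\le C\delta^3\exp\bigl(-cS/p^{3\alpha-2}\bigr).
\end{equation}
The parameter of the next step will be $\delta_1=\exp(-P^\alpha)=\exp(-p^{3\alpha})$.

\emph{The new point.} There are $p^4-1$ nonzero classes $b$ in \eqref{fold}. Each is at distance at least $c/P\ge\delta^4$ from $\Gamma_p^*$. Apply \eqref{ldt} to all of them with $S=p^{3\alpha}/2$. The excluded sets have total measure at most $Cp^4\delta^3e^{-cp^2}$. So there is $t_1$, with $|t_1-t_0|\le\delta^3/2$, such that $d_p(k(t_1)+b)\ge\sqrt{\delta_1}$ for all these $b$.

Thus $\lambda$ is a simple eigenvalue of \eqref{fold} at $k(t_1)$, separated by $\sqrt{\delta_1}$ from the others. By Lemma \ref{L:pert}, $H_P(k)$ has an isolated simple eigenvalue $E_1(k)$ with
$$|E_1(k)-E(k)|\le C\rho^2\nu\qquad\text{for }|k-k(t_1)|\le c\sqrt{\delta_1}/\rho .$$
Since $\partial_1E\ge1$, the equation $E_1(\varkappa_1(t),t)=\lambda$ has an analytic solution with
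\begin{equation}\label{close}
|\varkappa_1(t)-\varkappa(t)|\le C\rho^2\nu\qquad\text{for }|t-t_1|\le\delta_1 .
\end{equation}
Note that $\nu$ is smaller than any fixed power of $\delta_1$. By Cauchy's estimates and the remarks after Definition \ref{D:adm}, conditions (A1) and (A2) hold for $H_P$ at the point $(\varkappa_1(t_1),t_1)$, with $\delta_1$ in place of $\delta$.

\emph{Condition} (A3). Let $\dist(b,\Gamma_P^*)\ge\delta_1^4$. Put $I_1=[t_1-\delta_1^3,t_1+\delta_1^3]\subset I$ and $\mu=2\exp(-p^{6\alpha})$. For each of the $p^4$ classes $b'\in(b+\Gamma_P^*)/\Gamma_p^*$, we estimate the measure of the set of $t\in I_1$ with $d_p(k(t)+b')\le\mu$.

If $\dist(b',\Gamma_p^*)\ge\delta^4$, this measure is at most $C\exp(-cp^{3\alpha+2})$, by \eqref{ldt}.

Otherwise we may assume that $\delta_1^4\le|b'|<\delta^4$. Then the only eigenvalue of $H_p(k(t)+b')$ near $\lambda$ is $E(k(t)+b')$, and
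$$|E(k(t)+b')-\lambda|\ge|\varkappa(t)+b_1'-\varkappa(t+b_2')|.$$
By \eqref{shift}, the measure is at most $4(2p)^{m+1}\mu\delta_1^{-4}$.

The sum of all these measures is less than $\delta_1^3=\exp(-3p^{3\alpha})$. So there is $t\in I_1$ at which the spectrum of \eqref{fold}, taken at $k(t)+b$, is at distance at least $\mu$ from $\lambda$. We now replace $H_p$ by $H_P$ and $\varkappa$ by $\varkappa_1$. By \eqref{close} and the min-max principle, the eigenvalues near $\lambda$ move by at most $C\rho^3\nu<\mu/2$. Since $\mu/2=\exp(-P^{2\alpha})$, this proves (A3).
\end{proof}

\section{Proof of the Bethe--Sommerfeld Property.}\label{S:BS}

\subsection{High Energies.}

\begin{Thm}\label{T:BS}
Let $g_*/a_*$ be $\tau$-ruled and $\eta\ge24\tau+108$. There are $\varepsilon>0$ and $\lambda_*$ such that the spectrum of every operator \eqref{H} satisfying \eqref{decay} and \eqref{small} contains $[\lambda_*,\infty)$.
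\end{Thm}

\begin{proof}
Take $\varepsilon$ from Lemma \ref{L:kam}. Let $\lambda$ be large, let $p_1$ be given by \eqref{p1}, and put $p_{n+1}=p_n^3$. By \eqref{decay}, the coefficients of $H_{p_{n+1}}$ and $H_{p_n}$ differ by at most
$$C\exp(-2^\eta p_n^\eta)\le\exp(-2p_n^{6\alpha}).$$
By Lemmas \ref{L:first} and \ref{L:step}, all the operators $H_{p_n}$ are admissible. In particular, $\lambda\in\spec H_{p_n}$ for every $n$.

The corresponding operators $a(H_{p_n}-\lambda)$, taken with the truncated $a$, converge to $a(H-\lambda)$ in norm as maps from $W_2^1(\R^2)$ to its dual. None of them is invertible, so neither is the limit. Hence $\lambda\in\spec H$. The lower bound on $\lambda$ used here depends only on $g_*$, $a_*$, $\Gamma$, $\sigma$, $\eta$ and $\hat C$.
\end{proof}

\subsection{Weakly Modulated Media.}

\begin{Thm}\label{T:nogap}
Let $g_*=I$, $a_*=1$, $V=0$ and $\eta\ge132$. If \eqref{small} holds with a sufficiently small $\varepsilon$, then $\spec H=[0,\infty)$.
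\end{Thm}

\begin{proof}
We take $\tau=1$. By Theorem \ref{T:BS}, there is $\lambda_*\ge4$ such that $[\lambda_*,\infty)\subset\spec H$ for all small $\varepsilon$. Let $1\le\lambda\le\lambda_*$; in this proof, the constants may depend on $\lambda_*$.

We claim that $-\Delta$, regarded as $p\Gamma$-periodic, is admissible for all large $p$. Use the standard coordinates and the arc $k(t)=(\sqrt{\lambda-t^2},t)$, $|t|\le1/4$. Condition (A2) holds at each of its points. The eigenvalues at $k(t)+b$ are
$$\lambda+2k(t)\cdot b'+|b'|^2,\qquad b'\in b+\Gamma_p^*,$$
and at most $Cp^2$ of them come within $1$ of $\lambda$. For $b'\ne0$, such an eigenvalue is within $\mu$ of $\lambda$ on a set of measure at most $C\sqrt{\mu/|b'|}$. Put $\delta=p^{-10m}$. Taking $b=0$ and $\mu=\delta$, we find $t_0\in[-1/8,1/8]$ for which (A1) holds. Taking $\mu=\delta^{12}$, we obtain (A3), because $Cp^2\delta^4<\delta^3$. This proves the claim.

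Fix such a period $p_1\ge p_*$, the same for all $\lambda\in[1,\lambda_*]$. Start the procedure with $-\Delta$ in place of $H_{p_1}$. Lemma \ref{L:step} applies at the first step if $\varepsilon\le c\exp(-2p_1^{6\alpha})$, and at the later steps as before. Hence $[1,\lambda_*]\subset\spec H$.

This argument used only the supremum norms of the components on $\R^2$. These norms do not change when $g_r(x)$, $a_r(x)$ are replaced by $g_r(2^jx)$, $a_r(2^jx)$, $j\ge1$, and the new components are still $2^r\Gamma$-periodic. The new operator is unitarily equivalent to $4^jH$. Therefore $[4^{-j},4^{1-j}]\subset\spec H$ for every $j\ge1$. Finally, $H\ge0$ and the spectrum is closed.
\end{proof}

\section{Absolute Continuity of the Spectrum.}\label{S:ac}

In this section we assume only \eqref{decay}, with $\eta\ge4K+6$. Conjugating by $a^{1/2}$, we write $H$ and $H_p$ as operators of the form $D\cdot GD+W$ in $L_2(\R^2)$. Their coefficients are uniformly bounded in a fixed complex strip. Those of $H_p$ and $H_{p/2}$ differ there by at most
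$$\nu=C\exp(-p^\eta).$$

Fix a bounded interval $J$ and a function $f\in C_0^\infty(\R^2)$. From now on, constants may depend on $J$, $f$ and $H$, and $p$ is large. We write $X\lesssim Y$ if $X\le p^CY$.

\subsection{Lines in the Space of Quasimomenta.}

The next lemma is a quantitative form of Thomas' argument \cite{Th}. As in \cite{KuL,SS}, we apply that argument in isothermal coordinates. We use three standard facts from \cite[Chapters 3, 5 and 15]{AIM}.
\begin{enumerate}
\item A smooth Beltrami equation with dilatation at most $K$ has a solution $\Phi$ that is a diffeomorphism of $\C$. It is unique up to composition with a complex affine map.
\item This solution satisfies $|\Phi(x')-\Phi(x)|\le Ct^K|\Phi(x'')-\Phi(x)|$ whenever $t=|x'-x|/|x''-x|\ge1$, with $C$ depending only on an upper bound for $K$.
\item If the Beltrami coefficient is bounded in $C^1$, then on each disk of some fixed radius there is a local solution $\chi$ with $\|(\chi')^{\pm1}\|\le C$.
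\end{enumerate}

\begin{Lem}\label{L:line}
Put $\theta=p^{-4K-4}$. There is a unit vector $e$, depending on $p$, with the following property. Let $k^0\in\R^2$ and $\dist(\lambda,J)\le1$. Then $\lambda$ is an eigenvalue of $H_p(k^0+se)$ for $\lesssim1$ values of $s\in[-1,1]$, and
\begin{equation}\label{holder}
\meas\{s\in[-1,1]:d_p(k^0+se)\le t\}\lesssim t^\theta,\qquad0<t<1 .
\end{equation}
\end{Lem}

\begin{proof}
Conjugation by $(\det G)^{1/4}$ reduces the equation $(H_p-\lambda)u=0$ to
$$(D\cdot G_1D+W_1-\lambda w_1)u=0,$$
where $\det G_1=1$, $W_1$ is bounded, and $c\le w_1\le C$. Let $\Phi$ be a global isothermal coordinate for $G_1$. For large $p$ its dilatation is at most $K+1/4$.

By uniqueness, each translation from $p\Gamma$ is conjugated by $\Phi$ to a complex affine map. This map has no fixed point, so it is a translation. Hence $\Phi(x)=Mx+\psi(x)$ with $\psi$ periodic. The map $M=\lim_{R\to\infty}\Phi(Rx)/R$ obeys the same dilatation bound. Normalizing $\det M=1$, we get $\|M^{\pm1}\|\le C$.

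Apply the second fact with $x'-x$ a basis vector of $p\Gamma$. It gives $|\Phi(x'')-\Phi(x)|\ge cp^{3/4-K}$ when $|x''-x|$ is a fixed small constant. Near $x$, the map $\Phi$ is the composition of a local solution $\chi$ and a univalent function. Koebe's distortion theorem therefore gives
$$\det\Phi'(x)\ge cp^{3/2-2K}.$$
In the new coordinates the equation becomes $(-\Delta+U)u=0$, where $U=(W_1-\lambda w_1)/\det\Phi'$. Thus $|U|\le p^{2K-1}$, and the weight that multiplies $\lambda$ obeys the same bound.

Let $\mathbf b$ be a basis vector of the new lattice $pM\Gamma$. In the new quasimomentum, consider the line $k(z)=\tilde k^0+z\mathbf b/|\mathbf b|$, where $\tilde k^0=(M^T)^{-1}k^0$. We define $e$ as its direction in the old quasimomentum. Choose a real $s_1$, $|s_1|\le1$, with $k(s_1)\cdot\mathbf b\in\pi+2\pi\Z$. Put $\rho=p^{2K+1/2}$ (in this proof $\rho$ is not $\sqrt\lambda$) and $z_1=s_1+i\rho$. For every vector $q$ of the dual lattice,
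$$\bigl|\operatorname{Im}\bigl((q+k(z_1))\cdot(q+k(z_1))\bigr)\bigr|\ge2\pi\rho/|\mathbf b|\ge2\sup|U|+1 .$$
So $T(k(z_1))=(D+k(z_1))^2+U$ is invertible, and $\|\cT(k(z_1))^{-1}\|\lesssim1$.

Apply Lemma \ref{L:cartan} with $\ell=2\rho$ and $L=C\log p$. Here $\rho^2p^2L=o(1/\theta)$. It remains to note that $d_p\le t$ implies $1/t\lesssim\|\cT^{-1}\|$.
\end{proof}

We regard both $H_p$ and $H_{p/2}$ as $p\Gamma$-periodic, and cut a fundamental parallelogram of $\Gamma_p^*$ into segments parallel to $e$. Fix one such segment $\{k^0+se:s\in S\}$, $S\subset[-1/2,1/2]$, and put
$$A(s)=H_p(k^0+se),\qquad\tilde A(s)=H_{p/2}(k^0+se).$$
Then
$$A(s+z)=A(s)+zB(s)+z^2C_0,$$
where $B(s)$ is a symmetric operator of first order and $C_0$ is bounded.

Let $E_1(s)\le E_2(s)\le\dots$ be the eigenvalues of $A(s)$. They are piecewise analytic. By the min-max principle, there is $N\le Cp^2$ such that $\sup J+1<E_N(s)\le C$ for all $s$. In particular, $|E_j'|\le C$ for $j\le N$.

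The sum $\Sigma_j(s)=E_1(s)+\dots+E_j(s)$ is the minimum of $\sum_{i\le j}\langle A(s)\phi_i,\phi_i\rangle$ over orthonormal $j$-tuples. Hence $\Sigma_j(s)-CNs^2$ is concave for $j\le N$, and
\begin{equation}\label{bv}
\sum_{j\le N}\operatorname{Var}_{[-1,1]}E_j'\lesssim1 .
\end{equation}

Let $f_s$ be the periodization of $e^{-i(k^0+se)\cdot x}f(x)$. It is entire in $s$, and $\|f_s\|\le C$ for $|\operatorname{Im}s|\le1$. Define $\mu^S$ as the integral over $s\in S$ of the spectral measure of $A(s)$ and $f_s$. Define $\tilde\mu^S$ in the same way from $\tilde A(s)$.

\subsection{The Exceptional Set of Energies.}

Put
$$\delta=\exp(-p^{4K+5}),\qquad\ell=\delta^{1/2},\qquad w=\delta^{1/8},\qquad v=\delta^{1/16}.$$
Then $\delta^\theta=e^{-p}$, and $\nu$ is smaller than any fixed power of $\delta$. Let
$$\beta_j(s)=\bigl(E_j(s+\ell)-E_j(s)\bigr)/\ell .$$
We call a pair $(j,s)$, with $j\le N$ and $s\in S$, \emph{slow} if $|\beta_j(s)|\le v$. We call a point $s\in S$ \emph{regular} if
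$$\sum_{j\le N}\operatorname{Var}_{[s-\ell,s+\ell]}E_j'\le w .$$
By \eqref{bv}, the irregular points are covered by $\lesssim1/w$ intervals of length $4\ell$.

\begin{Lem}\label{L:slow}
The numbers $E_j(s)$, where $(j,s)$ is slow, are covered by $\lesssim1$ intervals of length $Cv$.
\end{Lem}

\begin{proof}
By analytic elliptic regularity, the first $N$ eigenfunctions of $A(s)$ extend to a complex strip of fixed width, with uniformly bounded $L_2$-norms. So their Fourier coefficients decay exponentially. Let $A^\flat(s)$ be the compression of $A(s)$ to the modes $|q|\le p^{4K+6}$. It is a Hermitian matrix of size $\lesssim1$, quadratic in $s$. By the min-max principle, its eigenvalues satisfy $|E_j^\flat-E_j|\le\delta$ for $j\le N$.

Let $Q(s,\lambda)$ be the square-free part of $\det(A^\flat(s)-\lambda)$. Choose $v'\in[2v,3v]$ so that the curve $Q=0$ contains no line of slope $\pm v'$. Then $Q$ has no common factor with $\partial_\lambda Q$ or with $\partial_sQ\pm v'\partial_\lambda Q$. By B\'ezout's theorem, these three polynomials have $\lesssim1$ zeros on the curve. The abscissas of these zeros divide $[-1,1]$ into $\lesssim1$ open intervals. On each interval, every $E_j^\flat$ is analytic and $|E_j^\flat{}'|-v'$ has a fixed sign.

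Consider the values of $E_j^\flat$, $j\le N$, at the division points and on the intervals where $|E_j^\flat{}'|<v'$. They are covered by $\lesssim1$ intervals of length $Cv$. If $(j,s)$ is slow, then $|E_j^\flat(s+\ell)-E_j^\flat(s)|<2v\ell$. By the mean value theorem, $[s,s+\ell]$ contains a division point or a point with $|E_j^\flat{}'|<v'$. Hence $E_j(s)$ is within $C\ell$ of one of the values just considered.
\end{proof}

We now define two unions of intervals.
\begin{enumerate}
\item The set $\cE_1$ consists of $\lesssim1$ intervals of length $Cv$. It contains the closed $\delta$-neighborhoods of the numbers $E_j(s)$, $j\le N$, for which $(j,s)$ is slow or $s$ is an endpoint of $S$.
\item The set $\cE_2$ has measure $\lesssim\ell/w=\delta^{3/8}$. It contains the closed $\delta$-neighborhoods of the numbers $E_j(s)$, $j\le N$, for which $s$ is irregular.
\end{enumerate}
Put $\cE=(\cE_1\cup\cE_2)\cap J$.

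\begin{Lem}\label{L:mass}
The estimate $\mu^S(\cE)\le e^{-cp}$ holds.
\end{Lem}

\begin{proof}
It is enough to estimate $\meas\{s\in S:E_j(s)\in\cE\}$ for each $j\le N$. By \eqref{holder}, the points with $E_j(s)\in\cE_1\cap J$ have measure $\lesssim v^\theta=e^{-p/16}$. The irregular points have measure $\lesssim\delta^{3/8}$.

Any remaining point $s$ is regular, and $(j,s)$ is not slow. So $|E_j'(s)|\ge v-w\ge v/2$ wherever the derivative exists. By Lemma \ref{L:line}, $E_j$ takes each value in $J$ at $\lesssim1$ points. Changing variables, we see that the remaining points have measure $\lesssim\meas(\cE_2)/v\lesssim\delta^{5/16}$.
\end{proof}

\begin{Lem}\label{L:sign}
Let $\lambda\in J\setminus\cE$ and $s\in S$. Suppose that the spectral projection $\Pi$ of $A(s)$ for the interval $[\lambda-\delta,\lambda+\delta]$ is not zero. Then, on $\Ran\Pi$, either $\Pi B(s)\Pi\ge v/2$ or $\Pi B(s)\Pi\le-v/2$.
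\end{Lem}

\begin{proof}
Let $E_j(s)$ be the lowest eigenvalue in the interval. Since $\lambda\notin\cE$, the point $s$ is regular and $|\beta_j(s)|>v$. Let $\phi_1,\dots,\phi_{j-1}$ be the first $j-1$ orthonormal eigenvectors, and let $\phi_j$ be an arbitrary unit vector in $\Ran\Pi$. Use $\phi_1,\dots,\phi_i$ as trial vectors at the points $s\pm\ell$. For $i=j-1$ and $i=j$ this gives
$$\Sigma_i(s\pm\ell)\le\Sigma_i(s)+2\delta\pm\ell\sum_{n\le i}\langle B(s)\phi_n,\phi_n\rangle+CN\ell^2 .$$
On the other hand, since $s$ is regular,
$$\Sigma_i(s\pm\ell)=\Sigma_i(s)\pm\ell\sum_{n\le i}\beta_n(s)+O(\ell w).$$
Comparing these for both signs, and using $\delta=\ell^2$ and $N\ell\le w$, we obtain
$$\sum_{n\le i}\langle B(s)\phi_n,\phi_n\rangle=\sum_{n\le i}\beta_n(s)+O(w).$$
Subtracting the two cases gives $\langle B(s)\phi_j,\phi_j\rangle=\beta_j(s)+O(w)$. Since $w=o(v)$, the lemma follows.
\end{proof}

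\subsection{Comparison of Spectral Measures.}

\begin{Lem}\label{L:contour}
The measures $\mu^S$ and $\tilde\mu^S$ are absolutely continuous on $J\setminus\cE$. Their densities differ there by at most $C\nu\delta^{-6}$.
\end{Lem}

\begin{proof}
Fix $\lambda\in J\setminus\cE$ and put $d(s)=\dist(\lambda,\spec A(s))$. By Lemma \ref{L:sign}, the set $\{s\in S:d(s)\le\delta\}$ is a disjoint union $X_+\cup X_-$, according to the sign of $\Pi B\Pi$. Both parts are closed. Indeed, if $s_n\to s$ within one part, then normalized eigenvectors at $s_n$ in the corresponding spectral subspaces converge in $W_2^1$, along a subsequence, to a vector in the range of $\Pi$ at $s$. Neither part contains an endpoint of $S$.

Define
$$y(s)=\mp\delta^2\min\{1,\,2-2d(s)/\delta\}\quad\text{for }s\in X_\pm,$$
and $y(s)=0$ elsewhere. This is a Lipschitz function. The contour $\mathcal C=\{s+iy(s):s\in S\}$ has the same endpoints as $S$, and its length is bounded. We claim that
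\begin{equation}\label{res}
\|(A(z)-\zeta)^{-1}\|\le C\delta^{-3}\qquad\text{for }z\in\mathcal C,\quad\zeta\in[\lambda,\lambda+i].
\end{equation}

If $d(s)\ge\delta/2$, this follows from the Neumann series, because $\|yB(s)(A(s)-\zeta)^{-1}\|\le C\delta$.

Otherwise $|y|=\delta^2$. For the same reason, the compression of $A(z)-\zeta$ to $\Ran(I-\Pi)$ has an inverse of norm at most $C/\delta$. The off-diagonal blocks are $O(\delta^2)$. So the Schur complement on $\Ran\Pi$ equals
$$\Pi\bigl(A(s)-\zeta+iyB(s)\bigr)\Pi+O(\delta^3).$$
By the choice of the sign of $y$, its imaginary part is at most $-\delta^2v/2+C\delta^3\le-\delta^3$. This proves \eqref{res}.

The operator $\tilde A(z)-A(z)$ is $A(z)$-bounded, with bounds $C\nu$. Hence \eqref{res} holds for $\tilde A$ as well, and the two resolvents differ by at most $C\nu\delta^{-6}$.

The Borel transform of $\mu^S$ is
$$F(\zeta)=\int_S\langle(A(z)-\zeta)^{-1}f_z,f_{\bar z}\rangle\,dz .$$
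For $\zeta$ near $\lambda+i$, the integrand is analytic in $z$ for $|\operatorname{Im}z|\le\delta^2$, so we may replace $S$ by $\mathcal C$. By \eqref{res}, the integral over $\mathcal C$ is analytic in $\zeta$ near the segment $[\lambda,\lambda+i]$. It therefore equals $F(\zeta)$ on $(\lambda,\lambda+i]$. The same is true of the Borel transform $\tilde F$ of $\tilde\mu^S$. Thus both limits $F(\lambda+i0)$ and $\tilde F(\lambda+i0)$ are finite, and they differ by at most $C\nu\delta^{-6}$.

The singular part of a measure is carried by the set where the imaginary part of its Borel transform tends to infinity. The density is $\pi^{-1}$ times the boundary value of this imaginary part. The lemma follows.
\end{proof}

\subsection{Proof of Absolute Continuity.}

\begin{Thm}\label{T:ac}
If \eqref{decay} holds with $\eta\ge4K+6$, then the spectrum of $H$ is purely absolutely continuous.
\end{Thm}

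\begin{proof}
Let $\chi\in C_0^\infty(J)$, $0\le\chi\le1$. Since $\tilde A(s)-A(s)$ is $A(s)$-bounded with bounds $C\nu$, the Helffer--Sj\"ostrand formula gives $\|\chi(A(s))-\chi(\tilde A(s))\|\le C\nu$. So the total masses of $\chi\mu^S$ and $\chi\tilde\mu^S$ differ by at most $C\nu$. By Lemma \ref{L:contour},
$$\int_\cE\chi\,d\tilde\mu^S\le\mu^S(\cE)+C\nu\delta^{-6}.$$
Combining this with Lemmas \ref{L:mass} and \ref{L:contour}, we see that the total variation of $\chi(\mu^S-\tilde\mu^S)$ is at most $Ce^{-cp}$, uniformly in the segment $S$.

Let $\mu_p$ be the spectral measure of $H_p$ and $f$. By Bloch theory, $\mu_p$ is the integral of $\mu^S$ over all the segments, divided by the area of the parallelogram. The measure $\mu_{p/2}$ is obtained in the same way from $\tilde\mu^S$. Hence
$$\|\chi(\mu_p-\mu_{p/2})\|\le Cp^2e^{-cp},$$
and the measures $\chi\mu_p$ converge in total variation as $p=2^j\to\infty$.

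For large $p$, each of them is absolutely continuous. Indeed, the functions $E_j$ are piecewise analytic, and by Lemma \ref{L:line} they take no value in $J$ on a whole interval. Since $H_p\to H$ in the norm resolvent sense, the limit is $\chi\mu$, where $\mu$ is the spectral measure of $H$ and $f$. Thus $\chi\mu$ is absolutely continuous. As $J$ and $\chi$ are arbitrary, so is $\mu$. The absolutely continuous subspace of $H$ is closed and contains $C_0^\infty(\R^2)$, so it is the whole space.
\end{proof}

\end{document}
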